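\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}

\title{Clique Minors and the Cost of Stability:\\
Fractional Thickets, Trellises and Hardness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a coalition game on an interaction graph $G$, only connected sets of agents
create wealth. The relative cost of stability of the game is the integrality gap
of a packing LP. Bousquet, Li and Vetta bounded the worst gap on $G$ between two
powers of the thicket number, and showed that the thicket number does not
determine it. We show that, for every graph, the worst gap is within a factor two
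of the fractional thicket number, which measures a fractional clique minor.

Our main theorem is that this quantity, and the Hadwiger number itself, are hard
to approximate within an almost polynomial factor. Every constant factor is
NP-hard, the factor $2^{(\log n)^{1-\varepsilon}}$ is impossible unless NP has
quasi-polynomial time algorithms, and the factor $n^{c/\log\log n}$ is impossible
under the Exponential Time Hypothesis. For the Hadwiger number, the best previous
result known to us excludes only an approximation scheme. High degrees are
essential to the hardness of the cost of stability. For graphs of bounded degree we
prove an approximate minmax theorem between fractional thickets and
decompositions that we call trellises, and obtain a polylogarithmic approximation
algorithm.
\end{abstract}

\section{Introduction}

A group of agents that creates wealth together must divide it so that no subgroup
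prefers to leave. In a \emph{coalition game} $\cG=(I,v)$, each set $S\subseteq I$
of agents can earn $v(S)\ge 0$ on its own. Myerson~\cite{Mye77} modeled limits on
communication by an \emph{interaction graph} $G$ with vertex set $I$. Call a set of
vertices \emph{connected} if it is non-empty and induces a connected subgraph. A
\emph{game on $G$} has $v(S)=0$ unless $S$ is connected. We exclude the game in
which every value is zero.

The cheapest payments that leave no coalition wishing to defect are given by the
first linear program below. The second is its dual.
\[
\begin{array}{lll}
\texttt{Covering-LP:} & \min \sum_{i} x_i
  & \text{s.t. } \sum_{i\in S}x_i\ge v(S)\ \ \forall S,\qquad x\ge 0,\\[5pt]
\texttt{Packing-LP:} & \max \sum_{S} v(S)\,y_S
  & \text{s.t. } \sum_{S\ni i}y_S\le 1\ \ \forall i,\qquad y\ge 0.
\end{array}
\]
Let $\rho^f(\cG)$ be their common optimum, and let $\rho(\cG)$ be the integral
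optimum of the \texttt{Packing-LP}. Thus $\rho(\cG)$ is the wealth that the agents
can really create by splitting into disjoint coalitions.

\subsection{The Cost of Stability of a Network}

The \emph{dual integrality gap} $\rho^f(\cG)/\rho(\cG)$ is the factor by which this
wealth must be subsidized to make the game stable. It is known as the
\emph{relative cost of stability}, and it defines the multiplicative least-core
(see~\cite{BEM09,BLV15}). Let $\gamma(G)$ be its supremum over all games on $G$.
We call $\gamma(G)$ the \emph{cost of stability of $G$}.

Forests have $\gamma(G)=1$~\cite{LOW92}. Bachrach et al.~\cite{BEM09} proved
$\gamma(G)\le\sqrt n$ for $n$ agents, and Meir et al.~\cite{MER13} proved
$\gamma(G)\le\omega(G)+1$, where $\omega$ is the treewidth. Bousquet, Li and
Vetta~\cite{BLV15} then studied \emph{thickets}, which are families of pairwise
intersecting connected sets. The \emph{thicket number} $\tau(G)$ is the largest
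number of vertices needed to hit a thicket, and it is within a factor two of
$\omega(G)+1$. They proved that $\tau(G)$ is exactly the worst ratio between the
integral optima of the two programs. For the cost of stability they obtained
\[
 c\cdot\tau(G)^{\delta}\ \le\ \gamma(G)\ \le\ \tau(G)
\]
for some constants $c,\delta>0$. The known constructions of brambles of small size
or congestion~\cite{GM09,HKPS22} reach the square root of the treewidth, up to
logarithmic factors. But no bound in terms of treewidth can be much more precise
than this: $\gamma$ has order $\tau$ on grids and order $\sqrt\tau$ on
cliques~\cite{BLV15}.

Two questions therefore remain. (i) Which structure in a network determines its
cost of stability? (ii) Can that cost be estimated efficiently?

\subsection{Our Results}

Following~\cite{BLV15}, we write $\le_\exists$ for an inequality that holds for
some game on $G$, and $\le_\forall$ for one that holds for every game on $G$.

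A \emph{fractional thicket} assigns non-negative weights to the members of a
thicket so that each vertex lies in members of total weight at most one. The
\emph{fractional thicket number} $\tau^f(G)$ is the largest total weight of a
fractional thicket. It answers the first question.

\begin{theorem}\label{thm:gap}
For every interaction graph $G$,
\[
 \tau^f(G)\ \ \le_\exists\ \ \frac{\rho^f(\cG)}{\rho(\cG)}\ \ \le_\forall\ \ 2\,\tau^f(G).
\]
\end{theorem}

The proof, in Section~\ref{sec:gap}, is a short deduction from a theorem of Reed and
Seymour~\cite{RS98} on fractional colorings.

Theorem~\ref{thm:gap} turns the second question into one about clique minors. The
\emph{Hadwiger number} $h(G)$ is the largest $k$ such that $K_k$ is a minor of $G$.
Two vertex sets \emph{touch} if they intersect or are joined by an edge, and a
\emph{bramble} is a family of pairwise touching connected sets. Define
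\emph{fractional brambles}, and their largest total weight $\beta^f(G)$, as we did
for thickets. This is the \emph{fractional Hadwiger number} studied by
Fox~\cite{Fox11} and Pedersen~\cite{Ped11}. It is at least $h(G)$ and at least
$\tau^f(G)$.

Computing $h(G)$ is NP-hard~\cite{Epp09}. Alon, Lingas and Wahl\'en~\cite{ALW07}
gave an $O(\sqrt n)$-approximation algorithm, and Wahl\'en~\cite{Wah09} showed that
there is no polynomial-time approximation scheme unless $\mathrm{P}=\mathrm{NP}$.
We know of no earlier result that excludes, say, a $2$-approximation. Our main
theorem, proved in Section~\ref{sec:hard}, is the following.

\begin{theorem}\label{thm:hard}
There is a deterministic algorithm that, given a 3-CNF formula $\Phi$ and an integer
$R\ge1$, runs in time $|\Phi|^{O(R)}$ and outputs a graph $G$ and an integer
$k\ge 2^R$ such that:
\begin{enumerate}[(a)]
\item if $\Phi$ is satisfiable, then $h(G)\ge k$;
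\item if $\Phi$ is unsatisfiable, then $h(G)\le\beta^f(G)\le 2^{-R}k$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:hard}
The following hold, on $n$-vertex graphs, for each of the Hadwiger number $h$, the
fractional Hadwiger number $\beta^f$, the fractional thicket number $\tau^f$ and the
cost of stability $\gamma$.
\begin{enumerate}[(i)]
\item It is NP-hard to approximate within any constant factor.
\item For every $\varepsilon>0$, it has no polynomial-time
$2^{(\log n)^{1-\varepsilon}}$-approximation unless every problem in NP can be solved
in quasi-polynomial time.
\item For some $c>0$, it has no polynomial-time $n^{c/\log\log n}$-approximation
unless the Exponential Time Hypothesis fails.
\end{enumerate}
\end{corollary}

Treewidth behaves very differently. Bonnet~\cite{Bon26} recently proved that it is
NP-hard to approximate within any constant, but it can be approximated within
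$O(\sqrt{\log n})$~\cite{FHL08}, and hence so can the thicket number. Under the
assumption in (ii), no parameter that is this easy to estimate can track the cost of
stability. We do not obtain hardness for a fixed power of $n$, and we leave that as
an open question.

The hard graphs have vertices of high degree, and for the cost of stability this
cannot be avoided. In Section~\ref{sec:trellis} we introduce \emph{trellises}. These
are tree-shaped decompositions that pay for the sum of the squares of the cuts around
a node. Write $\theta(G)$ for the least width of a trellis of $G$.

\begin{theorem}\label{thm:trellis}
Let $G$ have $n$ vertices and maximum degree $\Delta\ge1$. For some
$\Lambda=O(\log^2 n\log\log n)$,
\[
 \frac{\theta(G)}{46\,\Lambda\Delta}\ \ \le_\exists\ \
 \frac{\rho^f(\cG)}{\rho(\cG)}\ \ \le_\forall\ \ 2\,\theta(G).
\]
Moreover, in polynomial time one can find a trellis of some width $w$ together with
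a fractional thicket of weight at least $w/(46\Lambda\Delta)$.
\end{theorem}

So on networks of bounded degree the cost of stability can be estimated within a
polylogarithmic factor, with a certificate for each of the two bounds.

\section{Fractional Thickets and Trellises}\label{sec:trellis}

Logarithms are to base two. We speak of vertices and edges in $G$, and of nodes and
links in a decomposition tree.

\subsection{Fractional Thickets and Brambles}

Let $y$ be a fractional thicket or bramble of total weight $W$. We will bound
$W^2=\sum_{S,S'}y_Sy_{S'}$ by giving the ordered pair $(S,S')$ the weight
$y_Sy_{S'}$ and asking where its two sets meet. Since each vertex carries weight at
most one, we have the following rule.
\begin{quote}
$(\ast)$ For any set $\Pi$ of ordered pairs of vertices, the pairs $(S,S')$ such that
$S\times S'$ meets $\Pi$ have total weight at most $|\Pi|$.
\end{quote}

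\noindent{\tt Example 1: Trees.} Pairwise intersecting subtrees of a tree share a
vertex, by the Helly property. So a tree has $\tau^f=1$.\\

\noindent{\tt Example 2: Cliques.} Applying $(\ast)$ to the pairs $(u,u)$ shows that
$\tau^f\le\sqrt n$ in every graph. In particular $\tau^f(K_n)\le\sqrt n$, although
$\beta^f(K_n)=n$.\\

\noindent{\tt Example 3: Grids.} In the $k\times k$ grid, give weight $\frac12$ to the
union of row $i$ and column $i$, for each $i$, as in~\cite{BLV15}. Together with the
previous example this gives $k/2\le\tau^f\le k$.\\

Subdividing edges converts touching into intersecting.

\begin{lemma}\label{lem:subdivide}
Let $G'$ be obtained from $G$ by subdividing every edge once. Then
$\frac12h(G)\le\tau^f(G')\le\beta^f(G)$.
\end{lemma}
\begin{proof}
Take the branch sets of a largest clique minor of $G$, and add to each of them all
adjacent subdividing vertices. The resulting sets form a thicket of $G'$, and each
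vertex is in at most two of them. Weights of $\frac12$ give the first inequality.

Now take a fractional thicket of $G'$. If one member is a single subdividing vertex,
the total weight is at most $1\le\beta^f(G)$. Otherwise, restrict every member to
$V(G)$. The restrictions are connected in $G$. If two members share a subdividing
vertex, then each contains an end of the corresponding edge, so their restrictions
touch. We obtain a fractional bramble of $G$ with the same weight.
\end{proof}

\subsection{Trellises}

A \emph{trellis} of $G=(V,E)$ is a tree $T$ together with a partition of $V$ into
possibly empty sets $V_t$, one for each node $t$. Each link $e$ of $T$ splits $V$
into two sides. Let $c(e)$ be the number of edges of $G$ between them. The
\emph{load} of a node $t$ is
\[
 |V_t|+\sum_{e\ni t}c(e)^2 .
\]
The \emph{width} of the trellis is the square root of the largest load, and
$\theta(G)$ is the least width of a trellis of $G$.

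\begin{lemma}\label{lem:weak}
Every graph satisfies $\tau^f(G)\le\theta(G)$.
\end{lemma}
\begin{proof}
Take a trellis $T$ and a fractional thicket of weight $W$. For each member $S$, let
$T(S)$ be the smallest subtree containing every node $t$ with
$V_t\cap S\ne\emptyset$. These subtrees pairwise intersect, so they share a node $t$.

Let members $S$ and $S'$ share a vertex $u$. The pairs with $u\in V_t$ have weight at
most $|V_t|$, by $(\ast)$. Otherwise $u$ lies beyond some link $e$ at $t$, and $e$
belongs to both $T(S)$ and $T(S')$. Then $S$ has vertices on both sides of $e$. As
$S$ is connected, it contains both ends of one of the $c(e)$ edges between the
sides. The members with this property have total weight at most $c(e)$. The same
applies to $S'$, so these pairs have weight at most $c(e)^2$. Hence $W^2$ is at most
the load of $t$.
\end{proof}

A converse must depend on the degree. In a star on $n$ vertices, the node holding the
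center has load at least $n$, whereas $\tau^f=1$.

\subsection{The Thicket-Trellis Duality Theorem}

\begin{theorem}\label{thm:duality}
Given a graph $G$ with maximum degree $\Delta\ge1$, one can find in polynomial time a
trellis of some width $w$ and a fractional thicket of weight at least
$w/(46\Lambda\Delta)$, where $\Lambda=O(\log^2n\log\log n)$.
\end{theorem}

We use the decomposition trees of R\"acke~\cite{Rac02}, in the following form.

\begin{theorem}[Harrelson, Hildrum and Rao~\cite{HHR03}]\label{thm:racke}
Given a connected graph $G$ on $n\ge2$ vertices, one can find in polynomial time a
tree $T_0$, whose leaves are the vertices of $G$, with the following property for some
$1\le\Lambda=O(\log^2n\log\log n)$. Take any demands between pairs of vertices such
that, for each link $e$, the demand between the two sides of $e$ is at most $c(e)$.
Then the demands can be routed fractionally in $G$ with at most $\Lambda$ units of flow
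on each edge.
\end{theorem}

Suppose that $G$ is connected and $n\ge2$. Fix a node $t$ of $T_0$, and for each link
$e$ let $V^t_e$ be the set of vertices that $e$ separates from $t$. Call
$Z\subseteq V$ \emph{$t$-sparse} if $|Z\cap V^t_e|\le c(e)^2$ for every link $e$.
Greedily choose a maximal $t$-sparse set $Z_t$, and let $K=\max_t|Z_t|\ge1$.

\begin{lemma}\label{lem:findtrellis}
One can find in polynomial time a trellis of width at most $\sqrt{2K}$.
\end{lemma}

\begin{lemma}\label{lem:findthicket}
One can find in polynomial time a fractional thicket of weight at least
$\sqrt K/(32\Lambda\Delta)$.
\end{lemma}

As $32\sqrt2<46$, these lemmas give Theorem~\ref{thm:duality} for connected graphs. In
general we treat each component separately, giving an isolated vertex a one-node
trellis and weight one. We join the trellises by links with $c(e)=0$, and keep the
heaviest thicket. It remains to prove the two lemmas.

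\begin{proof}[Proof of Lemma~\ref{lem:findtrellis}]
For a node $t$, delete from $T_0$ the links with $|Z_t\cap V^t_e|=c(e)^2$. Let $C_t$ be
the component that contains $t$, and let $L_t$ be the set of links leaving $C_t$. By
maximality, every vertex of $G$ that lies in $C_t$ belongs to $Z_t$. The sets $V^t_e$
with $e\in L_t$ partition the other vertices. Hence
\begin{equation}\label{eq:local}
 |V\cap C_t|+\sum_{e\in L_t}c(e)^2=|Z_t|\le K .
\end{equation}
Root $T_0$ at any node $t_0$, and cut it into connected pieces from the top down. The
first piece is $C_{t_0}$. Whenever a link $e$ leaves a piece downwards and has lower end
$t$, form a new piece from the nodes of $C_t$ that lie below $e$. Contract each piece to
a node, holding the vertices of $G$ in that piece. This is a trellis.

In the piece with top node $t$, the vertices and the downward links contribute at most
$K$ to the load, by~\eqref{eq:local}. The upward link, if there is one, is a downward
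link of the parent piece, so it also contributes at most $K$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:findthicket}]
Choose $t$ with $|Z_t|=K$, and let $p$ be the largest power of two with $p^2\le K$. So
$p>\sqrt K/2$. If $p=1$, a single vertex of weight one suffices, so let $p\ge2$.

Choose $p^2$ vertices of $Z_t$, and number them $0,\dots,p^2-1$ in the order of a
depth-first search of $T_0$ from $t$. Place them in a $p\times p$ array by the classical
Z-order: the odd bits of a number give its row, and the even bits give its column. An
aligned block of $4^j$ numbers occupies $2^j$ rows and $2^j$ columns. An interval of
$z\ge1$ numbers lies in at most two such blocks with $2^j<2\sqrt z$. It therefore meets
at most $4\sqrt z$ rows and at most $4\sqrt z$ columns.

Let $X_i$ be the union of row $i$ and column $i$. Any two of these $p$ sets intersect.
For each link $e$, the chosen vertices in $V^t_e$ form an interval of at most $c(e)^2$
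numbers. So $V^t_e$ meets at most $8c(e)$ of the sets $X_i$.

For each $i$, put a unit demand between consecutive elements of $X_i$. At most two of
the demands of $X_i$ cross any link, so the total demand across $e$ is at most $16c(e)$.
By Theorem~\ref{thm:racke}, the demands can be routed with at most $16\Lambda$ units on
each edge. We find such a routing by linear programming, and decompose it into paths.

For each demand, choose one of its paths at random, with probability equal to its flow.
Let $H_i$ be the union of the paths chosen for $X_i$. It is connected and contains $X_i$,
so all the possible outcomes of $H_1,\dots,H_p$ together form a thicket. If $u\in H_i$,
then a path chosen for $X_i$ uses an edge at $u$. Thus
$\sum_i\Pr[u\in H_i]\le16\Lambda\Delta$. Give each outcome of each $H_i$ its probability
divided by $16\Lambda\Delta$. This is a fractional thicket of weight
$p/(16\Lambda\Delta)$.

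We did not use independence between the choices. So we may make all of them from a
single uniform number in $[0,1]$, and then there are only polynomially many outcomes.
\end{proof}

\section{The Dual Integrality Gap}\label{sec:gap}

In this section we prove Theorem~\ref{thm:gap}. We need the following result.

\begin{theorem}[Reed and Seymour~\cite{RS98}]\label{thm:rs}
Every graph $H$ has fractional chromatic number at most $2h(H)$. Consequently, for any
non-negative vertex weights, some stable set of $H$ has at least a $1/(2h(H))$ fraction
of the total weight.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
For the lower bound, take a fractional thicket of weight $\tau^f(G)$. Give value one to
its members and value zero to all other sets. No two members are disjoint, so
$\rho(\cG)=1$. The weights are feasible for the \texttt{Packing-LP}, so
$\rho^f(\cG)\ge\tau^f(G)$.

For the upper bound, take any game on $G$. Let $y$ be a rational optimal solution of the
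\texttt{Packing-LP}, supported on connected sets, and let $D$ be a common denominator of
its entries. Form a graph $H$ with $Dy_S$ vertices for each coalition $S$. Two vertices
are adjacent when their coalitions intersect. Each agent belongs to the coalitions of at
most $D$ vertices of $H$.

Take the branch sets of a largest clique minor of $H$, and replace each by the union of
its coalitions. These unions are connected in $G$, and they pairwise intersect. As the
branch sets are disjoint, each agent lies in at most $D$ of the unions. Giving each union
weight $1/D$ shows that $h(H)\le D\,\tau^f(G)$.

Now weight each vertex of $H$ by the value of its coalition. The total is
$D\rho^f(\cG)$. A stable set of $H$ is a family of disjoint coalitions, so
Theorem~\ref{thm:rs} gives
\[
 \rho(\cG)\ \ge\ \frac{D\rho^f(\cG)}{2h(H)}\ \ge\ \frac{\rho^f(\cG)}{2\tau^f(G)}. \qedhere
\]
\end{proof}

Theorem~\ref{thm:trellis} now follows from Theorem~\ref{thm:gap}, Lemma~\ref{lem:weak}
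and Theorem~\ref{thm:duality}.

\section{The Hardness of Finding Clique Minors}\label{sec:hard}

Before proving Theorem~\ref{thm:hard}, we show that it implies the corollary.

\begin{proof}[Proof of Corollary~\ref{cor:hard}]
For $h$ and $\beta^f$, Theorem~\ref{thm:hard} gives a gap of $2^R$. For $\tau^f$ and
$\gamma$, subdivide every edge of $G$. By Lemma~\ref{lem:subdivide} and
Theorem~\ref{thm:gap}, both parameters are then at least $k/2$ if $\Phi$ is satisfiable,
and at most $2\cdot2^{-R}k$ if it is not. So in all four cases the gap is at least
$2^{R-2}$, on a graph with $2^R\le n\le|\Phi|^{O(R)}$ vertices.

For (i), take $R$ constant. For (ii), take $R=\lceil(\log|\Phi|)^{2/\varepsilon}\rceil$.
The reduction then runs in quasi-polynomial time, and $\log n=O(R^{1+\varepsilon/2})$,
so $(\log n)^{1-\varepsilon}=o(R)$. For (iii), take $R=\lceil|\Phi|^{1/4}\rceil$. Then
$\log\log n\ge\frac14\log|\Phi|$, so $\log n/\log\log n=O(R)$, and
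$n^{c/\log\log n}\le2^{R/2}$ for a small constant $c$. A formula with $\nu$ variables and
no repeated clause has size $O(\nu^3\log\nu)$. An approximation algorithm would therefore
decide it in time $2^{o(\nu)}$.
\end{proof}

Here is the idea of the reduction. The graph has $k$ \emph{roots} and many disjoint
gadgets, called \emph{beds}. Each bed is a copy of the question graph of a two-prover
game, and each of its vertices is joined to one root for each possible answer. Answering
a question corresponds to contracting one of these edges. Correct answers will make every
two roots adjacent.

The difficulty is that wrong answers also create adjacencies, and a branch set may wander
anywhere inside a bed. We make such adjacencies useless by making them repetitive: in
whichever bed they occur, they join two roots from one fixed, sparse set of pairs. A
clique minor needs many \emph{different} adjacencies, so it needs many correct answers.

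We make no attempt to optimize the constants.

\subsection{A Two-Prover Game}

We start from the PCP theorem~\cite{ALMSS98,AS98}, in the form given by
Feige~\cite{Fei98}. There is a constant $\varepsilon_0>0$ and a polynomial-time map from
$\Phi$ to a 3-CNF formula $\Psi$ with the following properties. Each clause of $\Psi$ has
three distinct variables, and each variable occurs in five clauses. If $\Phi$ is
satisfiable, then so is $\Psi$. Otherwise every assignment violates at least an
$\varepsilon_0$ fraction of the clauses of $\Psi$.

Let $P$ be the set of variables and clauses of $\Psi$. Let $Q$ be the set of
\emph{occurrences}, that is, pairs $(C,x)$ where $x$ is a variable of the clause $C$. The
elements of $P\cup Q$ are the \emph{questions}. Let $L\subseteq P\times Q$ pair each
occurrence $(C,x)$ with $C$ and with $x$. Put $N=|L|=2|Q|$, and note that $|P|\le N$.

An \emph{answer} to a variable is a truth value. An answer to a clause $C$, or to an
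occurrence $(C,x)$, is one of the seven assignments that satisfy $C$. A \emph{claim} is a
question together with an answer to it. Let $F$ be the bipartite graph on the claims in
which $(p,a)$ and $(q,b)$ are adjacent when $(p,q)\in L$ and $a$ and $b$ agree on their
common variables. It has at most $14N$ vertices and maximum degree at most $20$. We regard
a claim as non-adjacent to itself.

In the game, a uniform pair $(p,q)\in L$ is drawn. One prover answers $p$, the other
answers $q$, and they win if their claims are adjacent. If $\Phi$ is satisfiable, they can
always win. If it is not, consider the assignment formed by the answers to the variables.
For each violated clause $C$, the answer to $C$ differs from this assignment on some
variable $x$, so the provers lose one of the two pairs at $(C,x)$. Hence they win with
probability at most $1-\varepsilon_0/6$.

By the parallel repetition theorem of Raz~\cite{Raz98}, there is then an absolute constant
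$s\in[\frac12,1)$ such that, for every $r$, they win all of $r$ independent parallel
rounds with probability at most $s^r$.

We need a version that tolerates a few bad coordinates, in which the two questions need
not even form a pair of $L$.

\begin{lemma}\label{lem:game}
There is a constant $\delta\in(0,1)$ with the following property. Suppose that $\Phi$ is
unsatisfiable, let $r\ge1$, and put $d=\delta r/\log N$. Assign a tuple of answers to each
tuple in $P^r$ and to each tuple in $Q^r$. Then there are at most $s^{r/4}N^r$ pairs in
$P^r\times Q^r$ whose claims are non-adjacent in at most $d$ coordinates.
\end{lemma}
\begin{proof}
Let $J$ be the set of coordinates in which the claims are non-adjacent. There are at most
$N^{2|J|}$ choices for the two questions in each of these coordinates, taken together. Once
they are fixed, the assigned answers form strategies for the other $r-|J|$ rounds. These
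strategies win on at most $(sN)^{r-|J|}$ tuples of question pairs. Put
$\lambda=s^{-1/2}-1\in(0,1)$. The number we want is at most
\[
 (sN)^r\sum_{|J|\le d}\Big(\frac Ns\Big)^{|J|}
 \ \le\ (sN)^r\Big(\frac N{s\lambda}\Big)^{d}(1+\lambda)^r
 \ =\ s^{r/2}N^r\Big(\frac N{s\lambda}\Big)^{d}.
\]
Let $c_0=1+\log\frac1{s\lambda}$ and $\delta=\frac1{4c_0}\log\frac1s$. Since $N\ge2$, the
last factor is at most $N^{c_0d}=2^{c_0\delta r}=s^{-r/4}$.
\end{proof}

We also need to number the pairs of $L$ by differences. Define
$\varphi:P\cup Q\to\Z_N$ as follows. It numbers the occurrences $0,\dots,N/2-1$, it is $0$
on variables, and it is $N/2$ on clauses. Then
\begin{equation}\label{eq:diff}
 (p,q)\mapsto\varphi(q)-\varphi(p)\quad\text{is a bijection from $L$ to $\Z_N$.}
\end{equation}

\subsection{Words}

We next encode claims by words. Adjacent claims will receive every possible pair of words,
whereas non-adjacent claims will receive only rare pairs. The use of pairs that are close
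in Hamming distance as a sparse exceptional set is modeled on the induced matching
constructions of Alon, Moitra and Sudakov~\cite{AMS13}. The colorings below are in the
spirit of Alon's logarithmic covers of complements of bounded-degree
graphs~\cite{Alo86}.

Let $\xi=2^{-44}$, and fix a field $\F$ of prime order at least $4^{1/\xi}$. Let
\[
 m=\Big\lceil\max\Big\{\frac{2\log(14N)}{\xi},\ \frac{2\log N}{\delta}\Big\}\Big\rceil=O(\log N).
\]
Two words of $\F^m$ are \emph{close} if they agree in at least $\xi m$ places. By a union
bound over the set of places, two independent uniform words are close with probability at
most
\begin{equation}\label{eq:close}
 2^m|\F|^{-\xi m}\le2^{-m}.
\end{equation}

\begin{lemma}\label{lem:colors}
In polynomial time one can find proper colorings $\chi_1,\dots,\chi_m$ of $F$, with colors
in $\F$, such that any two non-adjacent claims have the same color in at least $\xi m$ of
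them.
\end{lemma}
\begin{proof}
Fix a proper coloring of $F$ with the colors $1,\dots,21$. Mark each claim independently
with probability $\frac12$. Recolor with $0$ every marked claim that has no marked neighbor.
The new coloring is proper. Two non-adjacent claims both get color $0$ with probability at
least $2^{-42}=4\xi$, and this event depends on at most $42$ of the marks.

We choose the colorings one at a time. For a non-adjacent pair $x,x'$, let $a(x,x')$ count
the colorings chosen so far in which both have color $0$. Consider the potential
$\sum2^{-a(x,x')}$, summed over all non-adjacent pairs. A random new coloring multiplies it
by at most $1-2\xi$ in expectation. The method of conditional expectations finds such a
coloring in polynomial time. After $m$ steps, every non-adjacent pair satisfies
\[
 2^{-a(x,x')}\le(14N)^2(1-2\xi)^m\le(14N)^2\,2^{-2\xi m}\le2^{-\xi m}. \qedhere
\]
\end{proof}

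Let $\cA$ be the set of $m$-tuples $f=(f_1,\dots,f_m)$ of affine functions $\F\to\F$. So
$|\cA|=|\F|^{2m}$. For $f\in\cA$ and a claim $x$, define the word
\[
 f[x]=\big(f_1(\chi_1(x)),\dots,f_m(\chi_m(x))\big)\in\F^m .
\]
An affine function takes any prescribed values at two distinct points, and is determined by
them. Lemma~\ref{lem:colors} therefore gives the two properties we want.
\begin{enumerate}[(W1)]
\item If $x$ and $x'$ are adjacent, then $f\mapsto(f[x],f[x'])$ is a bijection from $\cA$ to
$\F^m\times\F^m$.
\item If $x$ and $x'$ are non-adjacent, then $f[x]$ and $f[x']$ are close for every $f\in\cA$.
\end{enumerate}

\subsection{Roots and Beds}

Let $r$ be the least integer with $6s^{r/8}\le2^{-R}$. So $R\le r=O(R)$. Put
\[
 M=14^r,\qquad \Gamma=\Z_N^{\,r}\times\Z_M\times\Z_M .
\]

Let $H$ be the bipartite graph with sides $P^r\times\Z_M$ and $Q^r\times\Z_M$ in which
$(\mathbf p,c)$ and $(\mathbf q,c')$ are adjacent when $(p_i,q_i)\in L$ for all $i$. Give
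each vertex of $H$ an \emph{offset} in $\Gamma$:
\[
 o(\mathbf p,c)=(\varphi(p_1),\dots,\varphi(p_r),c,0),\qquad
 o(\mathbf q,c')=(\varphi(q_1),\dots,\varphi(q_r),0,c').
\]
By~\eqref{eq:diff}, each element of $\Gamma$ equals $o(\mathbf q,c')-o(\mathbf p,c)$ for
exactly one edge of $H$. For a vertex $w$ of $H$, write $w_1,\dots,w_r$ for its questions.
An \emph{answer to $w$} is a tuple $a=(a_1,\dots,a_r)$ of answers to these questions. There
are at most $7^r$ answers to $w$.

The graph $G$ is built as follows.
\begin{itemize}
\item The \emph{roots} are the elements of $\Gamma\times(\F^m)^r$. No two roots are adjacent.
Their number is $k=|\Gamma|\,|\F|^{mr}$.
\item For each $g\in\Gamma$ and each $\mathbf f=(f^1,\dots,f^r)\in\cA^r$ there is a separate
copy of $H$, called the \emph{bed} $(g,\mathbf f)$. Its vertices are called \emph{shoots}.
\item In the bed $(g,\mathbf f)$, for each shoot $w$ and each answer $a$ to $w$, we join $w$
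to the root
\[
 u_{g,\mathbf f}(w,a)=\big(g+o(w),\ f^1[(w_1,a_1)],\ \dots,\ f^r[(w_r,a_r)]\big).
\]
\end{itemize}

There are $|\Gamma|\,|\F|^{2mr}=k^2/|\Gamma|$ beds. Each has at most
$2N^rM=2|\Gamma|/M$ shoots. Since $k\ge M$, it follows that
\begin{equation}\label{eq:counts}
 |V(G)|\le\frac{3k^2}{M}\le3\cdot2^{-r}k^2,\qquad
 \#\{\text{root--shoot edges}\}\le\frac{2\cdot7^rk^2}{M}=2\cdot2^{-r}k^2 .
\end{equation}
As $m=O(\log N)$ and $\F$ is fixed, we have $2^R\le k\le N^{O(r)}$, and $G$ can be built in
time $|\Phi|^{O(R)}$. Theorem~\ref{thm:hard} now follows from the next two lemmas.

\begin{lemma}\label{lem:yes}
If $\Phi$ is satisfiable, then $h(G)\ge k$.
\end{lemma}
\begin{proof}
Answer every question according to a satisfying assignment of $\Psi$. This gives an answer
$a(w)$ to each vertex $w$ of $H$. In each bed $(g,\mathbf f)$, attach the shoot $w$ to the
root $u_{g,\mathbf f}(w,a(w))$. This partitions $V(G)$ into $k$ stars, one centered at each
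root.

Take two distinct roots $(g_1,z_1,\dots,z_r)$ and $(g_2,z'_1,\dots,z'_r)$. Choose the edge
$ww'$ of $H$ with $o(w')-o(w)=g_2-g_1$, where $w$ is on the side of $P$, and put
$g=g_1-o(w)$. In each coordinate $i$, the claims $x_i=(w_i,a(w)_i)$ and
$x'_i=(w'_i,a(w')_i)$ are adjacent in $F$. By (W1) there is $f^i\in\cA$ with $f^i[x_i]=z_i$
and $f^i[x'_i]=z'_i$. In the bed $(g,\mathbf f)$, the adjacent shoots $w$ and $w'$ are
attached to our two roots. So the stars are the branch sets of a $K_k$ minor.
\end{proof}

\begin{lemma}\label{lem:no}
If $\Phi$ is unsatisfiable, then $\beta^f(G)\le6s^{r/8}k\le2^{-R}k$.
\end{lemma}
\begin{proof}
Let $d=\delta r/\log N$, as in Lemma~\ref{lem:game}, and note that $d<r$. Call an ordered
pair of roots \emph{stale} if their words are close in more than $d$ of the $r$ coordinates.
For a uniform ordered pair of roots, let $X$ count the coordinates in which the words are
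close. The coordinates are independent, so~\eqref{eq:close} gives
$\mathbb E[2^{mX}]\le2^r$. Since $md\ge2r$, Markov's inequality gives
$\Pr[X>d]\le2^{r-md}\le2^{-r}$. Thus
\begin{equation}\label{eq:stale}
 \text{there are at most $2^{-r}k^2$ stale pairs.}
\end{equation}

Now take a fractional bramble $y$ of $G$. A member that contains no root lies within one
bed. Different beds do not touch, so all such members lie in the same bed. Their total
weight is at most the number of shoots in a bed, which is at most
$2|\Gamma|/M\le2s^{r/8}k$. Discard these members, and let $W$ be the weight that remains. It
suffices to prove that $W\le4s^{r/8}k$.

Let $S$ be a remaining member that meets a bed $(g,\mathbf f)$. It is connected and contains
a root, and every edge leaving the bed ends at a root. So there are a shoot $w$ of the bed
and an answer $a$ to $w$ such that $S$ contains both $w$ and $u_{g,\mathbf f}(w,a)$. Fix one
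such pair $(w,a)$. We call it the \emph{entrance} of $S$ to this bed, and we call
$u_{g,\mathbf f}(w,a)$ its \emph{entrance root}.

Every ordered pair $(S,S')$ of remaining members touches. It is therefore of at least one of
the following types.
\begin{enumerate}[(1)]
\item $S$ and $S'$ share a vertex, or are joined by a root--shoot edge.
\item $S$ and $S'$ meet a common bed, and their entrance roots for that bed form a stale pair.
\item $S$ and $S'$ meet a common bed, and their entrance roots for that bed do not form a
stale pair.
\end{enumerate}
By $(\ast)$ and~\eqref{eq:counts}, the pairs of type (1) have weight at most
$7\cdot2^{-r}k^2$. By $(\ast)$ and~\eqref{eq:stale}, the pairs of type (2) have weight at most
$2^{-r}k^2$ over all beds together.

We bound type (3) one bed at a time. In a fixed bed, let $\mu(w,a)$ be the total weight of the
members with entrance $(w,a)$. All of these members contain $w$, so
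\[
 \sum_a\mu(w,a)\le1\qquad\text{for every shoot $w$.}
\]
Call two entrances $(w,a)$ and $(w',a')$ \emph{compatible} if the claims $(w_i,a_i)$ and
$(w'_i,a'_i)$ are non-adjacent in at most $d$ coordinates $i$. By (W2), incompatible entrances
have a stale pair of roots. So the pairs of type (3) for this bed have weight at most
\begin{equation}\label{eq:compatible}
 \sum\mu(w,a)\,\mu(w',a'),
\end{equation}
where the sum is over ordered pairs of compatible entrances. Since $F$ is bipartite and $d<r$,
compatible entrances lie on opposite sides of $H$.

Fix $c,c'\in\Z_M$. Independently for each $\mathbf p\in P^r$, choose a random answer that
equals $a$ with probability at least $\mu((\mathbf p,c),a)$. Do the same for each
$\mathbf q\in Q^r$, using $\mu((\mathbf q,c'),\cdot)$. Consider the terms
of~\eqref{eq:compatible} with $w\in P^r\times\{c\}$ and $w'\in Q^r\times\{c'\}$. Their sum is
at most the expected number of pairs $(\mathbf p,\mathbf q)$ that receive compatible answers.
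By Lemma~\ref{lem:game}, this is at most $s^{r/4}N^r$.

Summing over $c$, $c'$ and the two orders, we see that~\eqref{eq:compatible} is at most
$2M^2s^{r/4}N^r=2s^{r/4}|\Gamma|$. There are $k^2/|\Gamma|$ beds, so the pairs of type (3) have
weight at most $2s^{r/4}k^2$. Finally, as $s\ge\frac12$,
\[
 W^2\ \le\ 8\cdot2^{-r}k^2+2s^{r/4}k^2\ \le\ 10\,s^{r/4}k^2 .
\]
Hence $W\le4s^{r/8}k$, as required.
\end{proof}

The branch sets in Lemma~\ref{lem:yes} are stars. So Corollary~\ref{cor:hard} also holds for
the largest clique minor whose branch sets have radius at most $\ell$, for every $\ell\ge1$.

\end{document}
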